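\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\Sig}{\Sigma}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\SpinC}{\mathrm{Spin}^c}

\title{Flags of attaching curves and a gluing formula for the full link Floer complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a connected surface $F$ of any genus cut a link $L$ in a closed three-manifold $Y$ into two tangles, with any number of strands. To each tangle we assign a flag, that is, a finite twisted complex of attaching curves on $F$, whose homotopy type is a topological invariant. Pairing the two flags gives the full link Floer complex of $(Y,L)$, with no variable or product of variables set to zero. We also recover its splitting by relative $\SpinC$ structures, and show that finitely many fillings of each tangle suffice for the computation.
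\end{abstract}
\maketitle

\section{Introduction}

The Floer invariants of knots and links \cite{OS1,Ra,OS2} all derive from one chain complex, defined over a ring with two variables $U,V$ for each component. Setting the variables to zero gives the hat theory, but many applications to concordance and surgery need the full complex.

Eftekhary \cite{E1} attached an invariant flag of three complexes to a null-homologous knot. He used such flags to express the hat complex of a knot lying on the torus along which two knot complements are glued, for two particular gluing maps; see also \cite{E2}. Bordered Floer homology \cite{LOT1,Za,HRW} and its relatives for tangles \cite{PV,Zi,OS4} now give gluing formulas along much more general surfaces, for quotients of the full complex such as the hat complex or the complex modulo $UV$. For the full complex, Zemke \cite{Z3} proved a gluing formula along tori disjoint from the link; see also \cite{LOT2}. To our knowledge no such formula was available when the link crosses the surface, apart from the connected sum formula. Here we prove one for every genus and every number of strands.

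A \emph{marked surface} is a closed oriented surface $\Sig$ with points $w_1,\dots,w_k$ and $z_1,\dots,z_k$, each having one of the colours $1,\dots,\ell$. Put
$$\F=\mathbb Z/2,\qquad R=\F[[U_1,V_1,\dots,U_\ell,V_\ell]],$$
and let $\m$ be the maximal ideal of $R$. An \emph{attaching set} $\gamma$ is a set of disjoint simple closed curves which cut $\Sig$ into planar pieces, each containing exactly one point $w$ and one point $z$, of the same colour. We only consider marked surfaces which have attaching sets. For two attaching sets, $CF(\gamma,\gamma')$ is the usual complex over $R$, summed over all $\SpinC$ structures. The points $w$ and $z$ of colour $i$ are recorded by $U_i$ and $V_i$. Counting holomorphic $(n+1)$-gons gives products $\mu_n$.

If $(\Sig,\gamma,\gamma')$ represents $(Y,L)$, we write $CFL(Y,L)$ for $CF(\gamma,\gamma')$. Each extra pair of marked points on a component of $L$ replaces this complex by two copies of itself \cite{Z2}.

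A \emph{flag} $D$ on $\Sig$ consists of attaching sets $\gamma_1,\dots,\gamma_m$ and elements $\delta_{ij}\in CF(\gamma_i,\gamma_j)$, for $i<j$, such that $\sum_n\mu_n(\delta,\dots,\delta)=0$. Two flags pair to give a finitely generated filtered complex
$$CF(D,D')=\bigoplus_{i,j}CF(\gamma_i,\gamma_j'),\qquad
\partial x=\sum\mu_n(\delta,\dots,\delta,x,\delta',\dots,\delta').$$
Section \ref{s:cat} deals with the choices involved, and defines the homotopy type of a flag.

Let $F$ be a connected marked surface. A \emph{tangle} bounded by $F$ is a compact connected oriented three-manifold $M$ with an identification $\partial M=\pm F$, together with a union $t$ of disjoint properly embedded arcs joining each $w$ to a $z$ of the same colour. An attaching set $\gamma$ determines a \emph{trivial} tangle $H_\gamma$, which is a handlebody with boundary-parallel arcs. Three tangles form a \emph{triad} if they are the surgeries on one knot in the complement of the arcs, along three slopes which pairwise meet once.

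\begin{thm}\label{t:flag}
Every tangle $M$ bounded by $F$ has a flag $D(M)$ on $F$, whose homotopy type is a topological invariant of $M$. The flag of $H_\gamma$ is $\gamma$, and the flags of a triad form an exact triangle.
\end{thm}

\begin{thm}\label{t:glue}
Let $(Y,L)=M_1\cup_FM_2$, where $M_1$ and $M_2$ are tangles with $\partial M_1=F=-\partial M_2$. Then there is a homotopy equivalence of complexes over $R$
$$CFL(Y,L)\simeq CF\big(D(M_1),D(M_2)\big).$$
\end{thm}

Any link can be isotoped so that each of its components meets $F$. So the theorem applies to every link and every connected separating surface. As in \cite{E1}, it gives a filtration whose quotients come from simple fillings: they are the complexes $CFL(H_{\gamma_i}\cup M_2)$, where the $\gamma_i$ are the terms of $D(M_1)$. A fixed finite list of fillings is enough.

\begin{thm}\label{t:finite}
For each $F$ there are finitely many trivial tangles $H_1,\dots,H_r$ and an $A_\infty$-algebra $\mathcal A$ over $R$ with the following property. Every tangle $M$ has an invariant $\mathcal A$-module $N(M)$, whose underlying complex is homotopy equivalent to $\bigoplus_iCFL(M\cup H_i)$, and
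$$CFL(M_1\cup_FM_2)\simeq N(M_1)\otimes_{\mathcal A}N(M_2),$$
where the tensor product is the derived one.
\end{thm}

These statements concern ungraded complexes. The next one restores the splitting by relative $\SpinC$ structures, and hence the Alexander gradings.

\begin{thm}\label{t:spinc}
Modulo $\m$, the flag $D(M)$ carries an isomorphism $\epsilon_M$ with its twist by the local system $\F[H_1(M\setminus t)]$, which is an invariant up to a unit. If the colours distinguish the components of $L$, then the pairs $(D(M_i),\epsilon_{M_i})$ determine $CFL(Y,L)$ as a complex graded by relative $\SpinC$ structures, up to an overall translation.
\end{thm}

The results have three limitations. We work in characteristic two. We do not give generators and relations for $\mathcal A$. We recover the Maslov grading of a knot only up to a shift on each indecomposable summand, although for knots in $S^3$ this determines the local equivalence class (Proposition \ref{p:maslov}).

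Several ideas in the proof come from elsewhere. Lekili and Perutz \cite{LePe} proposed placing bordered invariants in the Fukaya category of a symmetric product, and Auroux \cite{Au} developed this for the hat theory. Flags are a form of the hypercubes of attaching curves of \cite{MO}. Baldwin and Bloom showed that bordered three-manifolds are finitely generated under triads, with a view to pairing theorems in monopole Floer homology; see \cite{Cu,Ni}. The localization in Section \ref{s:cat} is due to Abouzaid and Seidel; see \cite[\S3]{GPS}. The degeneration in Section \ref{s:basic} follows \cite{Li,OS2,Z1,HHSZ}.

\section{Construction of the category of flags}\label{s:cat}

In this section and the next, $\Sig$ may be disconnected. All complexes are ungraded, so shift functors are the identity. A chain map between finitely generated free complexes over $R$ is a homotopy equivalence if it is a quasi-isomorphism modulo $\m$. Since $R$ has finite global dimension, quasi-isomorphic free complexes are homotopy equivalent.

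\subsection*{Standard facts}
A collection of attaching sets in general position is \emph{admissible} if every nonzero periodic domain missing the marked points has multiplicities of both signs. There are then finitely many nonnegative classes of polygons with given corners and given multiplicities at the marked points.

We use the cylindrical setting \cite{Li}. \emph{Floer data} for $\gamma_0,\dots,\gamma_n$ consist of a complex structure on $\Sig$ which depends on a conformal $(n+1)$-gon and a point in it. The data are translation invariant if $n=1$. In the ends and near degenerate polygons they agree with the data of the subcollections. The space of choices is convex in Beltrami coordinates, and generic data are regular. A class $\phi$ has expected dimension $\dim\phi=\operatorname{ind}\phi+n-2$.

Attaching sets are \emph{equivalent} if they differ by isotopies and handleslides away from the marked points. A pair $(\gamma,\gamma')$ is \emph{standard} if, on each component of $\Sig$, it represents an unlink in a connected sum of copies of $S^1\times S^2$, with two marked points on each link component. Equivalent sets form a standard pair. Write $\HFa=H_*(CF/\m)$. We use the following facts \cite{OS2,OS3,MO}.

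\begin{itemize}
\item[(F1)] For admissible collections and regular data, the $\mu_n$ satisfy the $A_\infty$ relations.
\item[(F2)] For a standard pair, $\HFa$ with its relative Maslov grading is the homology of a torus. Its top class lifts to a cycle of $CF$. We call a cycle \emph{leading} if its class in $\HFa$ has nonzero top component.
\item[(F3)] Multiplication on either side by a leading cycle between equivalent sets is a homotopy equivalence. The product of $\HFa$ of an equivalent pair with $\HFa$ of a standard pair is homogeneous, and takes the top classes to the top class. So such a product is leading exactly when both factors are.
\end{itemize}
The first part of (F3) is handleslide invariance, combined with the nilpotence of the classes of lower degree.

\subsection*{Systems}
We will stretch necks, and no single neck length serves infinitely many classes of polygons. We therefore allow sequences of Floer data. Fix a nonprincipal ultrafilter on $\mathbb N$.

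A \emph{system} consists of
\begin{itemize}
\item a countable poset $P$ in which each element has finitely many predecessors;
\item attaching sets $\gamma_i$, $i\in P$, such that every finite chain is admissible;
\item a sequence $J_\nu$ of regular Floer data for all finite chains.
\end{itemize}
The count of a class is the limit in $\F$, along the ultrafilter, of its $J_\nu$-counts. Modulo $\m^N$, the products for a given chain agree with those of $J_\nu$ for almost all $\nu$. A coefficientwise limit of cycles is a cycle. Hence (F1)--(F3) still hold. Constant sequences give the usual complexes.

A system is \emph{full} if every finite subset has a strict upper bound in every equivalence class of attaching sets. An \emph{initial segment} is a downward closed subset.

\begin{lem}\label{l:extend}
Every system is an initial segment of a full system.
\end{lem}
\begin{proof}
There are countably many equivalence classes, so it suffices to add a set $\gamma$ of a given class above a finite initial segment. From each side of each curve of $\gamma$, push a finger towards a marked point, until it enters a disc about that point which misses the finitely many older curves. If that curve has coefficient $a\neq0$ in the boundary of a periodic domain, the domain has multiplicities $a$ and $-a$ at the two fingertips. So the new chains are admissible. Extend each $J_\nu$ generically, by induction on the length of the chain.
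\end{proof}

Let $\cO_P$ be the $A_\infty$-category with objects $\gamma_i$, in which $\hom(\gamma_i,\gamma_j)$ is $CF(\gamma_i,\gamma_j)$ if $i<j$, is spanned by a strict unit if $i=j$, and is zero otherwise. Let $\cF_P$ be its localization at all leading cycles between equivalent sets, that is, the quotient by their cones \cite[\S3.1]{GPS}. Let $\cD_P$ be the triangulated homotopy category of twisted complexes over $\cF_P$. We write $\hom$ for morphism complexes and $\Hom$ for their homology.

\begin{lem}\label{l:local}
If $P$ is full and $i<j$, then $CF(\gamma_i,\gamma_j)\to\hom_{\cF_P}(\gamma_i,\gamma_j)$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
Choose a cofinal sequence $j=j_0<j_1<\cdots$ of sets equivalent to $\gamma_j$, joined by leading cycles. If $Z$ is one of the cones, then $\hom_{\cO_P}(Z,\gamma_{j_s})$ is contractible for large $s$, by (F3). So its mapping telescope over $s$ is contractible.

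Filter the morphism complexes of the quotient by the number of cones through which a word passes. In the telescope, every graded piece of positive length is then acyclic. Thus the telescopes of $CF(\gamma_i,\gamma_{j_s})$ and $\hom_{\cF_P}(\gamma_i,\gamma_{j_s})$ have the same homology. Both sequences consist of quasi-isomorphisms.
\end{proof}

Consequently an inclusion of full systems induces an equivalence of the categories $\cD_P$.

\begin{prop}\label{p:cat}
There is a triangulated category $\cD(\Sig)$ with an exact functor $\cD_P\to\cD(\Sig)$ for every system $P$. Up to isomorphism these functors commute with inclusions of systems. They are equivalences when $P$ is full.
\end{prop}
\begin{proof}
Given $P$ and a full system $Q$, choose a full $Q'$ having $P\sqcup Q$ as an initial segment. Define $\rho_{PQ}$ by $\cD_P\to\cD_{Q'}\xleftarrow{\sim}\cD_Q$. Two choices of $Q'$, glued along $P\sqcup Q$, form a system, which lies in a full one. So $\rho_{PQ}$ is well defined up to isomorphism. A full system containing $P\sqcup Q\sqcup Q_1$ shows that $\rho_{QQ_1}\rho_{PQ}\cong\rho_{PQ_1}$. If $P_0\subset P$, deleting $P\setminus P_0$ from $Q'$ leaves a full system, so $\rho_{PQ}$ restricts to $\rho_{P_0Q}$. Put $\cD(\Sig)=\cD_Q$.
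\end{proof}

Diffeomorphisms of marked surfaces act on these categories by transporting systems. An equivalence class of attaching sets determines an object up to isomorphism. By (F3) it makes sense to call a morphism between the members of a standard pair leading. Between equivalent sets, the leading morphisms are exactly the isomorphisms.

A flag is a twisted complex over some $\cO_P$ supported on a chain. Its \emph{homotopy type} is its isomorphism class in $\cD(\Sig)$. In any full system, every object of $\cD(\Sig)$ is represented by a flag lying above any prescribed finite set. Indeed, write the object as the cone of a morphism $X\to\gamma$ with $X$ shorter. Represent $X$ by a flag, place $\gamma$ above it, and use Lemma \ref{l:local} to represent the morphism in $\cO_P$. The same lemma gives
\begin{equation}\label{e:pair}
\hom(D,D')\simeq CF(D,D')
\end{equation}
when the flag $D'$ lies above $D$. This is the pairing meant in Theorem \ref{t:glue}. It may be computed with a constant sequence of data.

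\section{Basic properties}\label{s:basic}

A \emph{modification} $\Sig^+$ of $\Sig$ is obtained by blowing up finitely many points, called \emph{feet}, into circles, and gluing annuli and discs to these circles. Thus $\Sig^+$ contains $\Sig^\circ=\Sig\setminus\{\text{feet}\}$. Feet of annuli are unmarked. If the foot of a disc is marked, the marked point is placed in the disc. A modification with one annulus and no disc is a \emph{handle}.

Identify the interior of each annulus with $T^*S^1$. Let $\xi_i$ be the graph of $d(a_i\cos+b_i\sin)$, with $a_i,b_i$ generic. Two such circles meet in two points $\theta^+,\theta^-$, and there are two bigons from $\theta^+$ to $\theta^-$. The point $\theta^+$ is the unit of their Floer homology $H^*(S^1)$. When there are several annuli, $\xi_i$ and $\theta^+$ denote the unions over all of them.

If the $\gamma_i$ miss the feet, then the $\gamma_i\cup\xi_i$ are attaching sets on $\Sig^+$. They are admissible if the $\gamma_i$ are, because the $\xi_i$ are exact. We compare data on $\Sig^+$ with data on $\Sig$ by restricting both to $\Sig^\circ$, using the topology of smooth convergence on compact subsets, uniformly over the polygons.

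\begin{prop}\label{p:stretch}
Let $J$ be regular data for $\gamma_0,\dots,\gamma_n$, and let $N\geq1$. There is a neighbourhood $W$ of $J$ such that, for all regular data $J^+$ on $\Sig^+$ lying in $W$,
$$\mu_n(x_1\times\theta^+,\dots,x_n\times\theta^+)\equiv\mu_n(x_1,\dots,x_n)\times\theta^+\pmod{\m^N}.$$
This holds separately for each class $\phi$ on $\Sig$, if on the left we sum over the classes which restrict to $\phi$.
\end{prop}

\begin{proof}
Only finitely many classes $\phi^+$ on $\Sig^+$ are involved. Each restricts to a class $\phi$ on $\Sig$. The connected sum formula for the index gives
\begin{equation}\label{e:index}
\dim\phi^+=\dim\phi+m_{\rm out}-m_{\rm in},
\end{equation}
where $m_{\rm out}$ and $m_{\rm in}$ are the numbers of points $\theta^-$ in the output and in the inputs.

\emph{Step 1.} Suppose $\phi^+$ has possibly broken representatives for a sequence of data tending to $J$. Their parts over $\Sig^\circ$ have bounded energy and topology. By compactness and removal of singularities, a subsequence converges to a broken $J$-holomorphic representative of $\phi$, as in \cite[\S6, \S8]{Z1}. Boundary degenerations and nonconstant closed components have index at least two, and $J$ is regular. So this limit is unbroken if $\dim\phi=0$. If $\dim\phi<0$ it can exist only when $n=1$ and $\phi$ is constant.

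Choose a convex $W$ so small that all the other possibilities are excluded. By \eqref{e:index}, the only rigid polygons with inputs $\theta^+$ and some output $\theta^-$ are then the bigons in the annuli, which cancel in pairs.

\emph{Step 2.} Fix $\phi$ with $\dim\phi=0$. We claim that the count of polygons over $\phi$ with all corners $\theta^+$ does not depend on $J^+\in W$. Join two choices by a generic path in $W$. By Step 1, an end of the resulting one-dimensional moduli space consists of a polygon over $\phi$ together with strips which are constant over $\Sig$. These strips are bigons from $\theta^+$ to $\theta^-$, so they are attached at inputs. For dimension reasons there is exactly one. Exchanging it with the other bigon of the same annulus pairs off the ends, which proves the claim.

\emph{Step 3.} It remains to compute this count for one choice of data. If there are no annuli, transport $J$ by a diffeomorphism $\Sig\to\Sig^+$ which is the identity outside small discs about the feet. The counts then agree, and the proposition follows in this case. This case allows us to change $J$ on small discs about the feet without changing the relevant counts. So in general we may assume that $J$ is constant near the feet, and generic subject to this.

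Complete each annulus $T^*S^1=\mathbb C^*$ to $\mathbb{CP}^1$, and join it to $\Sig$ by long necks. We apply the compactness and gluing theorems for connected sums (\cite[Appendix A]{Li}, \cite[\S5]{OS2}). They identify the polygons to be counted with the following data: a polygon $u$ in the class $\phi$, with base $\Delta$; and, for each annulus, a holomorphic map $v\colon\Delta\to\mathbb{CP}^1$ with sides on the $\xi_i$ and corners $\theta^+$. The zeros and poles of $v$ must be the divisors $d_0,d_\infty\subset\Delta$ over which $u$ passes through the two feet.

The hypotheses of those theorems hold. For generic $J$ the divisors are reduced, disjoint and interior, which excludes sphere and disc bubbles in $\mathbb{CP}^1$. Nonconstant polygons in $\mathbb{CP}^1$ are automatically regular \cite[\S13]{Se}. Those with output $\theta^+$ and an input $\theta^-$ therefore realize a set of triples $(\Delta,d_0,d_\infty)$ of positive codimension, which is avoided for generic $J$. So $v$ does not break. Finally, the linearized problem for $v$ with fixed $(\Delta,d_0,d_\infty)$ has rank one and index zero on a disc, so it is invertible.

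Let $B$ be a quotient of Blaschke products on $\Delta$ with zeros $d_0$ and poles $d_\infty$. Then $v\mapsto v/B$ is a bijection onto the holomorphic maps $\Delta\to\mathbb C^*$ whose boundary conditions are the $\xi_i$ rotated by $-\arg B$, with the rotated corners $\theta^+$. These moving boundary conditions are graphs of exact one-forms. Such conditions, with given values at the corners, form a convex set. Counting maps from the fixed polygon $\Delta$ therefore induces the iterated product on the Floer homology $H^*(S^1)$ of exact graphs. The Floer differentials vanish and $\theta^+$ is the unit, so the number of maps $v$ is odd. Thus each $u$ is counted once.
\end{proof}

Let $P$ be a system whose curves miss the feet. A \emph{lift} of $P$ is a system $P^+$ with the same poset, sets $\gamma_i\cup\xi_i$, and some data $J_\nu^+$. We say that a statement holds for \emph{close} lifts if there are neighbourhoods $W_\nu$ of $J_\nu$ such that it holds whenever $J_\nu^+\in W_\nu$ for all $\nu$.

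\begin{thm}\label{t:S}
A modification induces an exact functor $S\colon\cD(\Sig)\to\cD(\Sig^+)$, well defined up to isomorphism and natural for diffeomorphisms. For any system $P$ missing the feet, and its close lifts, $S$ is given by $\gamma\mapsto\gamma\cup\xi$ and $x\mapsto x\times\theta^+$. Moreover:
\begin{enumerate}
\item $S$ takes leading morphisms to leading morphisms.
\item The functors of two handles with distinct feet on $\Sig$ commute up to isomorphism.
\item A diffeomorphism isotopic to the identity relative to the marked points acts on $\cD(\Sig)$ by a functor isomorphic to the identity.
\end{enumerate}
\end{thm}

\begin{proof}
Enumerate the chains of $P$. Apply Proposition \ref{p:stretch} to $J_\nu$ and the first $\nu$ chains, with $N=\nu$. In the limit, $x\mapsto x\times\theta^+$ is a strict functor $\cO_P\to\cO_{P^+}$ for close lifts.

Let $x\in CF(\gamma,\gamma')$ be leading, with $\gamma$ and $\gamma'$ equivalent. Take a small Hamiltonian translate $\gamma''$ of $\gamma$ and a leading cycle $x'\in CF(\gamma',\gamma'')$. Modulo $\m$, the complexes of $(\gamma,\gamma'')$ and of its lift have zero differential, so $\mu_2(x,x')\times\theta^+$ is leading. By Proposition \ref{p:stretch} and (F3), $x\times\theta^+$ is leading for close lifts. The strict functor thus descends to a functor $\cD_P\to\cD(\Sig^+)$.

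Given two systems $P$ and $P'$, embed $P\sqcup P'$ as an initial segment of a full system $Q$ missing the feet. A basic neighbourhood constrains finitely many chains, and the spaces of data are convex. So sufficiently close lifts of $P$ and $P'$ extend to a close lift of $Q$, and both functors are restrictions of the functor of $Q$. Taking $P'$ to be a copy of $P$ shows independence of the close lift. Taking $P'$ full defines $S$ and proves the stated description.

(1) Replace a standard pair by an equivalent one in which each foot lies in a region containing a marked point. Modulo $\m$, the lifted complex is then the tensor product of the old one with a copy of $\langle\theta^+,\theta^-\rangle$ for each annulus. The claim follows.

(2) A sufficiently close lift of a sufficiently close lift is a close lift for the modification with both annuli. So both composites are isomorphic to the functor of that modification.

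(3) Such a diffeomorphism is a product of diffeomorphisms supported in discs, each containing at most one marked point. Let $\psi$ be one of these. Regard $\Sig$ as a modification of a surface $\Sig_0$, with the supporting disc as the added piece. The functor $S$ of this modification is an equivalence, since the strict functor is an isomorphism between full systems. As $\psi$ takes close lifts to close lifts, $\psi_*S\cong S$. Hence $\psi_*\cong\mathrm{id}$.
\end{proof}

For a functor $S$, we call a morphism $\eta\colon SD\to X$ \emph{universal} if
$$\Hom(Z,D)\longrightarrow\Hom(SZ,X),\qquad x\longmapsto\eta\circ Sx,$$
is an isomorphism for all $Z$. The pair $(D,\eta)$ is then unique up to isomorphism. Universal morphisms $X\to SD$ are defined symmetrically.

\begin{lem}\label{l:cancel}
Let $S$ be the functor of a handle, and let $\alpha$ be an attaching set on $\Sig$. Let $d\subset\Sig^+$ be a simple closed curve which runs once over the handle and misses $\alpha$. Then all leading morphisms $S\alpha\to\alpha\cup d$ and $\alpha\cup d\to S\alpha$ are universal.
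\end{lem}
\begin{proof}
The two cases are symmetric, and we treat the first. By the five lemma it suffices to test against an attaching set $\beta$. Choose a disc in $\Sig\setminus\alpha$ containing the feet, the arc $d\cap\Sig^\circ$ and one marked point, and isotope $\beta$ off this disc. Take a close lift of the system $\beta<\alpha$. Place $\alpha'\cup d$ above it, where $\alpha'$ is a translate of $\alpha$.

Modulo $\m$, every domain is the disjoint union of a domain in $\Sig$ and a domain in the punctured torus formed by the handle and $d$. A leading cycle has the form $y\times p$, where $y$ is leading for $(\alpha,\alpha')$ and $p=\xi\cap d$. The punctured torus contributes a single triangle, with inputs $\theta^+,p$ and output $p'$. So the map to be tested is $x\mapsto\mu_2(x,y)\times p'$ modulo $\m$. It is a quasi-isomorphism by (F3), and therefore the map over $R$ is a homotopy equivalence.
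\end{proof}

\begin{lem}\label{l:triangle}
Let $\alpha\cup a_0$, $\alpha\cup a_1$, $\alpha\cup a_2$ be attaching sets on a connected surface. Suppose the curves $a_i$ pairwise meet once, and lie in a punctured torus missing $\alpha$ and the marked points. Then, in a suitable order, the three sets form an exact triangle in $\cD(\Sig)$.
\end{lem}
\begin{proof}
Compressing $\alpha$ gives a torus and some spheres, each with two marked points. The three sets are the images of the $a_i$ under a composite of handle functors. So we may work on the torus, where both marked points lie in the hexagonal region cut out by the $a_i$.

Use the order of \cite[\S4]{OS3}, and let $x_{ij}=a_i\cap a_j$. The rotation by $\pi$ about the centre of the hexagon pairs off the triangles counted by $\mu_2(x_{01},x_{12})$, preserving their weights. So $x_{12}$ defines a closed morphism $\operatorname{Cone}(x_{01})\to a_2$. The proof of \cite[Theorem 4.5]{OS3} shows that this morphism becomes a quasi-isomorphism modulo $\m$ after pairing with any attaching set. It is therefore an isomorphism.
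\end{proof}

\section{Gluing along a surface I: the flag of a tangle}

A class of tangles \emph{generates} the smallest class which contains it and which, with any two members of a triad, contains the third. The next two statements are purely topological, and in them we also allow surfaces without marked points. In that case they are a form of the theorem of Baldwin and Bloom.

Let $c$ be a nonseparating curve in a connected surface $\Sig$, and let $\Sig[c]$ be the surface compressed along $c$. If $M$ is bounded by $\Sig$, let $M[c]$ be the result of attaching a two-handle along $c$. If $M'$ is bounded by $\Sig[c]$, let $M'\langle c\rangle$ be the result of attaching a one-handle with belt circle $c$. Both operations preserve triads, and the second preserves trivial tangles.

Let $\cP(c)$ be the class of tangles $H\langle d\rangle$, where $H$ is trivial and $d$ meets $c$ transversely once. If $M\in\cP(c)$ then $M[c]$ is trivial, by handle cancellation.

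\begin{lem}\label{l:gen}
The class $\cP(c)$ generates every trivial tangle bounded by $\Sig$.
\end{lem}
\begin{proof}
First we show that $\cP(c)$ generates $H\langle c'\rangle$ whenever $H$ is trivial and $c'$ is a nonseparating curve meeting $c$ at most once. If they meet once there is nothing to prove. If they are disjoint, choose a curve $d$ meeting each of them once. Such a curve exists whether or not $c\cup c'$ separates. The image $d'$ of $d$ under the Dehn twist along $c'$ also meets $c$ once. Now $H\langle c'\rangle$ is the boundary sum of $H$ and a solid torus whose boundary contains $c'\cup d$. Surgery on the core of this solid torus gives the triad $H\langle c'\rangle,H\langle d\rangle,H\langle d'\rangle$, whose last two members lie in $\cP(c)$.

The pure mapping class group of the marked surface $\Sig$ is generated by the Dehn twists along finitely many nonseparating curves $c_1,\dots,c_s$ which pairwise meet at most once (\cite[\S4.4]{FM}, \cite[\S2]{LaPa}). We may assume $c_1=c$. Let $\cC$ be the class generated by all $H\langle c_i\rangle$ with $H$ trivial. By the first paragraph, each class $\cP(c_j)$ generates every member of $\cC$.

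Let $M\in\cC$. Then $M[c_j]$ is generated by trivial tangles, so $M[c_j]\langle c_j\rangle\in\cC$. This tangle is the surface-framed surgery on a copy of $c_j$ pushed into $M$. It forms a triad with $M$ and with $M$ reparametrized by either Dehn twist along $c_j$. So $\cC$ is invariant under the pure mapping class group. This group is transitive on the trivial tangles with a given matching of the marked points, and $\cC$ contains a trivial tangle for each matching. Hence $\cC$ contains all trivial tangles.
\end{proof}

\begin{prop}\label{p:gen}
Finitely many trivial tangles generate all tangles bounded by $F$.
\end{prop}
\begin{proof}
Every tangle is obtained from a trivial one by attaching two-handles along nonseparating curves. By Lemma \ref{l:gen}, each attachment preserves the property of being generated by trivial tangles. So trivial tangles generate.

If there are no marked points, the preceding proof shows that handlebodies are generated by the $H\langle c_i\rangle$. Finiteness then follows by induction on the genus, starting from the ball.

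In general, fix a matching of the marked points, and let $F'$ be $F$ with a tube joining each matched pair. Filling in the tubes turns every manifold bounded by $F'$ into a tangle. This operation preserves triads, and produces every tangle with the given matching. So finitely many tangles generate all others. Each of these is in turn generated by finitely many trivial tangles.
\end{proof}

\begin{lem}\label{l:two}
Let $S$ be an exact functor, and let $X_0,X_1,X_2$ form an exact triangle. If two of them admit universal morphisms $SD_i\to X_i$, then so does the third, and the $D_i$ form an exact triangle.
\end{lem}
\begin{proof}
Rotate the triangle so that the two are $X_0$ and $X_1$. By universality, the morphism $X_0\to X_1$ lifts to $D_0\to D_1$. Let $D_2$ be the cone of the lift, and complete the square to a morphism of triangles. The resulting morphism $SD_2\to X_2$ is universal by the five lemma.
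\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flag}]
Suppose $\partial M=-F$. A \emph{presentation} of $M$ is a decomposition into $F\times[0,1]$ with vertical strands, a sequence of one-handles, and a trivial tangle $H_\alpha$. It gives surfaces $F=\Sig_0,\Sig_1,\dots,\Sig_n$, each obtained from the previous one by a handle. Let $S\colon\cD(F)\to\cD(\Sig_n)$ be the composite functor.

We first show that the functor $Z\mapsto\Hom(SZ,\alpha)$ is an invariant of $M$ up to isomorphism. A presentation is a Heegaard splitting of the exterior of $t$, viewed as a sutured manifold. By the relative Reidemeister--Singer theorem \cite[\S2]{JTZ}, any two presentations are related, up to diffeomorphism, by the following moves:
\begin{itemize}
\item[(i)] an isotopy of the attaching map of a one-handle, carrying along the later data;
\item[(ii)] an interchange of two consecutive one-handles which are attached disjointly;
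\item[(iii)] a replacement of $\alpha$ by an equivalent set;
\item[(iv)] the addition of a last one-handle, together with a curve of $\alpha$ running once over it.
\end{itemize}
Move (i) preserves the functor by naturality and Theorem \ref{t:S}(3). Move (ii) does so by Theorem \ref{t:S}(2). Move (iii) replaces $\alpha$ by an isomorphic object. Move (iv) is covered by Lemma \ref{l:cancel}.

Next we show that this functor is representable, that is, that there is a universal morphism
$$\eta\colon S\,D(M)\longrightarrow\alpha.$$
For $M=H_\gamma$, the presentation with no handles gives $D(M)=\gamma$. Now consider a triad of surgeries on a knot. Join the knot to one strand by an arc, and choose a Heegaard splitting, relative to $F$, of the exterior of the strands, the knot and the arc. This gives presentations of the three tangles with the same one-handles, and with attaching sets as in Lemma \ref{l:triangle}. By Lemma \ref{l:two}, if two of the three functors are representable then so is the third, and the representing objects form an exact triangle. By Proposition \ref{p:gen}, the functor of every tangle is representable.

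The representing object $D(M)$ is unique up to isomorphism, and we have seen that it is represented by a flag. If $\partial M=F$, the same argument applies to $Z\mapsto\Hom(\alpha,SZ)$, and gives a universal morphism $\alpha\to S\,D(M)$.
\end{proof}

\section{Gluing along a surface II: the formula}

Let $S\colon\cD(\Sig)\to\cD(\Sig^+)$ be the functor of a handle on a connected surface. We need to know that universal morphisms for $S$ remain universal after other handles are added. The following criterion will be used twice.

\begin{lem}\label{l:crit}
Let $\Phi$ and $\Phi^+$ be exact functors defined on $\cD(\Sig)$ and $\cD(\Sig^+)$. Let $S'$ be an exact functor between their targets, with an isomorphism $\sigma\colon S'\Phi\to\Phi^+S$. Suppose that $\Phi^+(\eta)\circ\sigma$ is universal for $S'$ whenever $\eta\colon S\alpha\to\alpha\cup d$ is one of the leading morphisms of Lemma \ref{l:cancel}. Then the same holds for every universal morphism $\eta\colon SD\to X$.
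\end{lem}
\begin{proof}
By the proof of Theorem \ref{t:flag}, every attaching set on $\Sig^+$ admits a universal morphism. By Lemma \ref{l:two}, so does every object. Thus $S$ has a right adjoint $Q$, which is exact \cite[Lemma 5.3.6]{Ne}. For fixed $Z$, the counit gives a natural transformation
$$\Hom(Z,\Phi QX)\longrightarrow\Hom(S'Z,\Phi^+X)$$
between homological functors of $X$. We must show that it is an isomorphism.

By hypothesis it is one when $X=\alpha\cup d$. These objects are the flags of the tangles in $\cP(c)$, where $c$ is the belt circle of the handle. By Lemma \ref{l:gen} and Theorem \ref{t:flag}, applied to the surface $\Sig^+$, they generate $\cD(\Sig^+)$ as a triangulated category. The five lemma finishes the proof.
\end{proof}

The symmetric statement holds for universal morphisms $X\to SD$.

\begin{prop}\label{p:bc}
Let $T$ denote the functors of a second handle on $\Sig$, disjoint from the first, and let $\sigma\colon ST\to TS$ be an isomorphism. If $\eta\colon SD\to X$ is universal for $S$, then so is $T(\eta)\circ\sigma\colon S(TD)\to TX$.
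\end{prop}
\begin{proof}
Let $\eta\colon S\alpha\to\alpha\cup d$ be leading. Then $T(\eta)$ is leading by Theorem \ref{t:S}(1). The morphism $\sigma_\alpha$ is an isomorphism between equivalent sets, so it is leading too. By (F3), their composite $S(T\alpha)\to T\alpha\cup d$ is leading, and it is universal by Lemma \ref{l:cancel}. Now apply Lemma \ref{l:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:glue}]
Choose presentations of $M_1$ and $M_2$ in which all the one-handles are attached to $F$, along pairwise disjoint discs. Let $\alpha_i$ be the attaching set of $M_i$, let $S_i$ denote the functors which add the handles of $M_i$, and put $D_i=D(M_i)$. We have universal morphisms
$$\eta_1\colon\alpha_1\to S_1D_1,\qquad\eta_2\colon S_2D_2\to\alpha_2.$$

Starting from $H_{\alpha_1}$, the manifold $Y$ is built by attaching the handles of $M_1$ as two-handles, then those of $M_2$ as one-handles, and finally $H_{\alpha_2}$. The two groups of handles are disjoint, so we may attach the one-handles first. This gives the Heegaard diagram $(S_2\alpha_1,S_1\alpha_2)$ for $(Y,L)$, on the surface $F$ with all the handles added.

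Applying Proposition \ref{p:bc} one pair of handles at a time, we find that $S_1(\eta_2)\circ\sigma\colon S_2S_1D_2\to S_1\alpha_2$ is universal for $S_2$. Therefore
$$\Hom(D_1,D_2)\cong\Hom(\alpha_1,S_1D_2)\cong\Hom(S_2\alpha_1,S_1\alpha_2),$$
and the composite isomorphism is
\begin{equation}\label{e:glue}
x\longmapsto S_1(\eta_2)\circ\sigma\circ S_2S_1(x)\circ S_2(\eta_1).
\end{equation}
On morphism complexes, each step is given by strict functors, inverses of quasi-isomorphisms, and multiplication by cycles. All of these are $R$-linear. So $\hom(D_1,D_2)$ and $\hom(S_2\alpha_1,S_1\alpha_2)$ are quasi-isomorphic over $R$. By \eqref{e:pair}, the free complexes $CF(D_1,D_2)$ and $CFL(Y,L)$ are quasi-isomorphic, and hence homotopy equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}]
Let $H_i=H_{\gamma_i}$ be the generators given by Proposition \ref{p:gen}. Fix a full system on $F$, and put $G=\bigoplus\gamma_i$ and
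$$\mathcal A=\hom(G,G),\quad N(M_1)=\hom(D(M_1),G),\quad N(M_2)=\hom(G,D(M_2)).$$
Theorem \ref{t:flag} shows that the modules are invariants up to quasi-isomorphism, and Theorem \ref{t:glue} identifies their underlying complexes. The composition map
$$\hom(X,G)\otimes_{\mathcal A}\hom(G,X')\longrightarrow\hom(X,X')$$
is a quasi-isomorphism for $X'=G$. This property passes to summands and cones. By Proposition \ref{p:gen} and Theorem \ref{t:flag}, it holds for $X'=D(M_2)$. Take $X=D(M_1)$ and apply Theorem \ref{t:glue}.
\end{proof}

\section{Flags and gradings}

Exact triangles mix $\SpinC$ structures, so a flag is not itself graded. We record the grading by a symmetry of the flag instead.

Let $\Gamma$ be an abelian group and put $\Lambda=\F[\Gamma]$. Let $\cL$ be a rank one local system of $\Lambda$-modules on the complement of the marked points in $\Sig$, with monodromy in $\Gamma$. For a generator $x$, let $\cL_x$ be the tensor product of the fibres at its points.

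Given a system $P$, form the $A_\infty$-category over $\Lambda$ with objects $(\gamma_i,a)$, $a\in\mathbb Z$. Apart from the strict units, its morphisms are
$$\hom\big((\gamma_i,a),(\gamma_j,b)\big)=\bigoplus_x\Hom_\Lambda(\cL_x^{\otimes a},\cL_x^{\otimes b}),\qquad i<j.$$
The products count polygons missing the marked points, with parallel transport along the sides. The boundary of such a polygon has trivial monodromy. Hence $\tau(\gamma,a)=(\gamma,a+1)$ is a strict automorphism.

Localize at the $\tau$-translates of the reductions of the leading cycles between equivalent sets. Handleslide invariance holds with twisted coefficients, so Lemma \ref{l:local} and Proposition \ref{p:cat} apply unchanged. We get a triangulated category $\cD^\cL(\Sig)$ with an autoequivalence $\tau$, and a reduction functor $r\colon\cD(\Sig)\to\cD^\cL(\Sig)$ with $r\gamma=(\gamma,0)$. It satisfies
$$\Hom(rD,rD')=H_*\big(CF(D,D')/\m\big)\otimes\Lambda.$$

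If the local system on a modification is trivialized over the annuli, then $x\mapsto x\times\theta^+$ is again a strict functor, because Proposition \ref{p:stretch} holds class by class. These strict functors, and the inclusions of systems, commute strictly with $r$ and $\tau$. The functors and isomorphisms of Proposition \ref{p:cat} and Theorem \ref{t:S} were obtained from strictly commuting diagrams of such functors by inverting equivalences. They therefore have twisted versions which are compatible with $r$ and $\tau$. A change of trivialization multiplies the compatibility with $\tau$ by a unit of $\Lambda$.

The proof of Lemma \ref{l:cancel} applies equally to test objects $(\beta,a)$. By Lemma \ref{l:crit}, it follows that $r$ takes universal morphisms to universal morphisms.

\begin{proof}[Proof of Theorem \ref{t:spinc}]
Suppose $\cL$ is trivial along the curves of $\alpha$. A trivialization identifies $\Hom(\tau r\alpha,r\alpha)$ with $\HFa(\alpha,\alpha)\otimes\Lambda$. A generator $\epsilon_\alpha$ of the top degree is an isomorphism, and is unique up to a unit.

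If $\cL$ is also trivial along $\beta$, consider the operator
\begin{equation}\label{e:op}
g(x)=\epsilon_\beta\circ\tau(x)\circ\epsilon_\alpha^{-1}
\end{equation}
on $\HFa(\alpha,\beta)\otimes\Lambda$. Up to an overall unit, it multiplies each generator by the element of $\Gamma$ which compares the two trivializations there. For two generators, the ratio of these elements is the monodromy along a cycle joining them in $\alpha$ and returning in $\beta$. The class of this cycle in the link complement is Poincar\'e dual to the difference of their relative $\SpinC$ structures \cite[\S3]{OS2}.

Now take a presentation of a tangle $M$. Put $\Gamma=H_1(M\setminus t)$, and restrict the tautological local system to the surfaces of the presentation. It is trivial along $\alpha$ and along the belt circles. Since $r\eta$ is universal, there is a unique isomorphism
$$\epsilon_M\colon\tau rD(M)\longrightarrow rD(M)$$
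which $r\eta$ intertwines with $\epsilon_\alpha$.

Moves (i) and (ii) preserve the pair $(D(M),\epsilon_M)$ up to a unit, by the compatibility noted above. For moves (iii) and (iv), use leading cycles which reduce to the top class. Top classes are preserved by $S$, by $\tau$ and by the relevant products, and they span a module of rank one. So these cycles intertwine the isomorphisms $\epsilon$ up to a unit. This proves invariance.

For $(Y,L)=M_1\cup M_2$, extend scalars to $\Gamma=H_1(Y\setminus L)$. Using $\epsilon_{M_1}$ and $\epsilon_{M_2}$ in \eqref{e:op} gives an operator on $E\otimes\Lambda$, where $E=H_*(CF(D_1,D_2)/\m)$. Every ingredient of \eqref{e:glue} is compatible with $\tau$. Up to a unit, the gluing map therefore carries this operator to the operator $g$ of the Heegaard diagram $(S_2\alpha_1,S_1\alpha_2)$. Thus the $\SpinC$ summands of $E\cong\widehat{HFL}(Y,L)$ are the maximal subspaces of $E$ on which the operator acts by a scalar. The ratios of these scalars give the differences of the $\SpinC$ structures.

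Finally, the grading modulo $\m$ determines the graded complex. Pass to reduced complexes, whose differentials vanish modulo $\m$. Suppose two graded reduced complexes are related by an isomorphism $f$ which preserves the grading modulo $\m$. The part of $f$ of degree zero is a chain map and is invertible modulo $\m$. It is therefore a graded isomorphism.
\end{proof}

For the Maslov grading we have the following.

\begin{prop}\label{p:maslov}
Let $K$ be a knot in a homology sphere. Its ungraded complex over $\F[[U,V]]$ determines the indecomposable summands of its bigraded complex over $\F[U,V]$, each up to a shift. For $K\subset S^3$ it determines the local equivalence class, and hence $\tau(K)$, $\varepsilon(K)$, $\Upsilon_K$ and the $V_s(K)$.
\end{prop}
\begin{proof}
Let $C$ and $C'$ be reduced bigraded complexes whose completions are related by inverse isomorphisms $f$ and $h$. The homogeneous parts $f_d,h_d$ are chain maps. Let $X$ be an indecomposable summand of $C$, with inclusion $\iota$ and projection $\pi$. Then $\mathrm{id}_X=\sum_d\pi h_{-d}f_d\iota$, and the sum is finite. The endomorphisms of $X$ of degree zero form a local ring, so one of the terms is invertible. Hence a shift of $X$ is a summand of $C'$. Cancel its completion by the Krull--Schmidt theorem, and induct.

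For $K\subset S^3$, exactly one summand has nonzero homology after inverting $UV$. It represents the local equivalence class, and its shift is fixed by the normalization of the two Maslov gradings.
\end{proof}

\section{Examples; spheres and tori}

If $F$ is a sphere with two marked points, the only attaching set is the empty one. A flag is then a complex over $R$, and Theorem \ref{t:glue} is the connected sum formula.

If $F$ is a sphere with four marked points, an attaching set is a single curve. So the invariant of a four-ended tangle is an iterated cone of rational tangles. Once the two flags are known, the full complex of a link cut by a Conway sphere is a count of immersed polygons in that sphere.

Finally let $F$ be a torus, and let $K\subset F$ be a knot as in \cite{E1}. Push a short arc of $K$ into $M_2$ and the rest into $M_1$. Attaching sets are again single curves. The pure mapping class group of the twice-marked torus is generated by three twists: two along parallel curves separated by the marked points, and one along a dual curve. By the proofs of Lemma \ref{l:gen} and Proposition \ref{p:gen}, the three corresponding solid tori suffice in Theorem \ref{t:finite}. Any gluing map can be isotoped to match the short arcs, and flags are natural under diffeomorphisms. So one pair of flags computes the full knot Floer complex of $K$ for every gluing map.

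\begin{thebibliography}{HHSZ}

\bibitem[Au]{Au} Auroux, D., Fukaya categories of symmetric products and bordered Heegaard-Floer homology, arXiv:1001.4323.

\bibitem[Cu]{Cu} Culler, L., 3-manifolds modulo surgery triangles, arXiv:1410.3755.

\bibitem[E1]{E1} Eftekhary, E., Filtration of Heegaard Floer homology and gluing formulas, arXiv:math/0410356.

\bibitem[E2]{E2} Eftekhary, E., Floer homology and splicing knot complements, arXiv:0802.2874.

\bibitem[FM]{FM} Farb, B., Margalit, D., \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[GPS]{GPS} Ganatra, S., Pardon, J., Shende, V., Covariantly functorial wrapped Floer theory on Liouville sectors, \emph{Publ. Math. IH\'ES} 131 (2020).

\bibitem[HRW]{HRW} Hanselman, J., Rasmussen, J., Watson, L., Bordered Floer homology for manifolds with torus boundary via immersed curves, arXiv:1604.03466.

\bibitem[HHSZ]{HHSZ} Hendricks, K., Hom, J., Stoffregen, M., Zemke, I., Naturality and functoriality in involutive Heegaard Floer homology, arXiv:2201.12906.

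\bibitem[JTZ]{JTZ} Juh\'asz, A., Thurston, D., Zemke, I., Naturality and mapping class groups in Heegaard Floer homology, \emph{Mem. Amer. Math. Soc.} 273 (2021).

\bibitem[LaP]{LaPa} Labru\`ere, C., Paris, L., Presentations for the punctured mapping class groups in terms of Artin groups, \emph{Algebr. Geom. Topol.} 1 (2001).

\bibitem[LeP]{LePe} Lekili, Y., Perutz, T., Lagrangian correspondences and invariants for 3-manifolds with boundary, lecture at MSRI, March 2010.

\bibitem[Li]{Li} Lipshitz, R., A cylindrical reformulation of Heegaard Floer homology, \emph{Geom. Topol.} 10 (2006).

\bibitem[LOT1]{LOT1} Lipshitz, R., Ozsv\'ath, P., Thurston, D., Bordered Heegaard Floer homology, \emph{Mem. Amer. Math. Soc.} 254 (2018).

\bibitem[LOT2]{LOT2} Lipshitz, R., Ozsv\'ath, P., Thurston, D., Bordered $HF^-$ for three-manifolds with torus boundary, arXiv:2305.07754.

\bibitem[MO]{MO} Manolescu, C., Ozsv\'ath, P., Heegaard Floer homology and integer surgeries on links, arXiv:1011.1317.

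\bibitem[Ne]{Ne} Neeman, A., \emph{Triangulated categories}, Princeton Univ. Press, 2001.

\bibitem[Ni]{Ni} Ni, Y., Generation of sutured manifolds, arXiv:2502.02808.

\bibitem[OS1]{OS1} Ozsv\'ath, P., Szab\'o, Z., Holomorphic disks and knot invariants, \emph{Adv. Math.} 186 (2004).

\bibitem[OS2]{OS2} Ozsv\'ath, P., Szab\'o, Z., Holomorphic disks, link invariants and the multi-variable Alexander polynomial, \emph{Algebr. Geom. Topol.} 8 (2008).

\bibitem[OS3]{OS3} Ozsv\'ath, P., Szab\'o, Z., On the Heegaard Floer homology of branched double-covers, \emph{Adv. Math.} 194 (2005).

\bibitem[OS4]{OS4} Ozsv\'ath, P., Szab\'o, Z., Algebras with matchings and knot Floer homology, arXiv:1912.01657.

\bibitem[PV]{PV} Petkova, I., V\'ertesi, V., Combinatorial tangle Floer homology, \emph{Geom. Topol.} 20 (2016).

\bibitem[Ra]{Ra} Rasmussen, J., Floer homology and knot complements, arXiv:math/0306378.

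\bibitem[Se]{Se} Seidel, P., \emph{Fukaya categories and Picard--Lefschetz theory}, European Math. Soc., 2008.

\bibitem[Za]{Za} Zarev, R., Bordered Floer homology for sutured manifolds, arXiv:0908.1106.

\bibitem[Z1]{Z1} Zemke, I., Graph cobordisms and Heegaard Floer homology, arXiv:1512.01184.

\bibitem[Z2]{Z2} Zemke, I., Quasistabilization and basepoint moving maps in link Floer homology, \emph{Algebr. Geom. Topol.} 17 (2017).

\bibitem[Z3]{Z3} Zemke, I., Bordered manifolds with torus boundary and the link surgery formula, arXiv:2109.11520.

\bibitem[Zi]{Zi} Zibrowius, C., Peculiar modules for 4-ended tangles, \emph{J. Topol.} 13 (2020).

\end{thebibliography}
\end{document}
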